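\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\calT}{\mathcal T}
\newcommand{\calL}{\mathcal L}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\Def}{Def}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\setlist[enumerate]{label=(\roman*)}

\title{Stability and Invariant Random Subgroups beyond Amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Becker, Lubotzky and Thom proved that a finitely generated amenable group is stable in permutations exactly when all of its invariant random subgroups are co-sofic. We extend this criterion to a large class of non-amenable groups. They are built from amenable groups by amalgamating along finite subgroups, and along cyclic subgroups that are malnormal and hyperbolic in a free product. The extension concerns flexible stability, which for amenable groups is the same as stability. It rests on a combination theorem that holds over every finitely generated residually finite group. As an application, a graph of free groups with cyclic edge groups is flexibly stable if and only if it does not contain $F_2\times\ZZ$. Two examples show that the criterion extends neither to strict stability in our class, nor to flexible stability of all finitely presented groups.
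\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a group with a finite generating set $S$, and let $\pi\colon\FF\to\Gamma$ be the quotient map from the free group on $S$. Assigning a permutation of a finite set to each element of $S$ defines an action of $\FF$. The stability problem asks whether an assignment that nearly satisfies the relations of $\Gamma$ can be corrected, at few points, so as to satisfy them exactly.

\begin{defn}
A \emph{challenge} for $\Gamma$ is a sequence of finite $\FF$-sets $X_n$ in which each element of $\ker\pi$ moves $o(|X_n|)$ points. A \emph{flexible solution} is a sequence of $\Gamma$-sets $Y_n\supseteq X_n$ with $|Y_n|/|X_n|\to1$, such that the two actions of each $s\in S$ differ at $o(|X_n|)$ points of $X_n$. The group $\Gamma$ is \emph{flexibly P-stable} if every challenge has a flexible solution. It is \emph{P-stable} if one can always take $Y_n=X_n$ as sets.
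\end{defn}

Finite groups \cite{GR}, abelian groups \cite{AP} and virtually free groups \cite{LaL} are P-stable. The flexible notion is due to Becker and Lubotzky \cite{BL}, who showed that infinite sofic Kazhdan groups are never P-stable. Flexible P-stability holds for surface groups \cite{LLM} and for $\SL_d(\ZZ)$, $d\ge6$ \cite{Th}, and it fails for $F_2\times\ZZ$ \cite{Io}. For amenable groups the two notions coincide \cite[Lemma 3.2]{Io}.

The purpose of this paper is to carry the stability criterion of Becker, Lubotzky and Thom \cite{BLT} beyond amenable groups. We begin with two consequences.

\begin{thm}\label{thm:examples}~
\begin{enumerate}
\item The fundamental group of a finite graph of finitely generated free groups with cyclic edge groups is flexibly P-stable if and only if it has no subgroup isomorphic to $F_2\times\ZZ$.
\item Let $A_1,A_2,B$ be finitely generated, residually finite and flexibly P-stable. Let $w\in A_1*A_2$ generate a malnormal subgroup that is not conjugate into a factor, and let $c\in B$ have infinite order. Then $(A_1*A_2)*_{w=c}B$ is flexibly P-stable.
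\end{enumerate}
\end{thm}

Part (i) contains both the flexible stability of surface groups and the classification of the stable Baumslag--Solitar groups \cite{AP,BLT,Io}. It says that, in this class, Ioana's example is the only obstruction.

An \emph{invariant random subgroup} (IRS) of $\Gamma$ is a conjugation-invariant probability measure on its space of subgroups. It is \emph{co-sofic in $\Gamma$} if it is a weak-$*$ limit of IRSs concentrated on finite-index subgroups. It is \emph{co-sofic in $\FF$} if the same is true of its preimage in $\FF$. The main theorem of \cite{BLT} says that the condition
\begin{equation}\tag{$*$}\label{star}
\text{every IRS of $\Gamma$ that is co-sofic in $\FF$ is co-sofic in $\Gamma$}
\end{equation}
is necessary for P-stability, and is sufficient when $\Gamma$ is amenable. In the amenable case every IRS is co-sofic in $\FF$. In general this qualification is needed, since free groups have IRSs that are not co-sofic \cite{BCLV}.

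The criterion has been used to prove the stability of polycyclic groups and $\BS(1,n)$ \cite{BLT}, of the Grigorchuk group \cite{Zh} and of lamplighter groups \cite{LeL}. It has analogues for local stability \cite{Br} and very flexible stability \cite{Wil}, in which sufficiency is again proved for amenable groups. Becker, Lubotzky and Mosheiff \cite{BLM} isolated the property that amenability supplies, and called it Benjamini--Schramm rigidity. We establish its flexible form for the residually finite members of the following class.

\begin{defn}\label{def:graft}
Let $P$ be a finitely generated group, $F$ a free group of finite rank, and $G=P*F$. Let $c_1,\dots,c_r\in P$ have infinite order. Let $w_1,\dots,w_r\in G$ be elements, none conjugate into $P$, which generate a malnormal family: $g^{-1}\langle w_i\rangle g\cap\langle w_j\rangle\neq1$ only if $i=j$ and $g\in\langle w_i\rangle$. We call
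\begin{equation}\label{eq:graft}
\Gamma=\langle G,t_1,\dots,t_r\mid t_j^{-1}w_jt_j=c_j,\ 1\le j\le r\rangle
\end{equation}
a \emph{graft on $P$}. Let $\calT$ be the smallest class of groups that contains the finitely generated amenable groups and is closed under free products, HNN extensions along finite subgroups, grafts, and passing from $\Gamma*\ZZ$ to $\Gamma$.
\end{defn}

The last operation brings in amalgams and more general graphs of groups. For example, consider a finite graph of finitely generated groups with infinite cyclic edge groups, in which each edge joins an amenable group to a free group. If the edge groups at each free vertex form a malnormal family, then the fundamental group lies in $\calT$. Nothing is assumed about how the edge groups sit in the amenable groups.

\begin{thm}\label{thm:main}
A group $\Gamma\in\calT$ is flexibly P-stable if and only if it satisfies \eqref{star}.
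\end{thm}

For amenable $\Gamma$ this is the theorem of \cite{BLT}, which is the base of our induction. The inductive step needs no amenability.

\begin{thm}\label{thm:graft}
Let $\Gamma$ be a graft on a finitely generated residually finite group $P$. A challenge for $\Gamma$ has a flexible solution if and only if its restriction to $P$ has one.
\end{thm}

One would like to remove the word ``flexibly'' from Theorem \ref{thm:main}, or to remove the hypothesis $\Gamma\in\calT$. The examples $\SL_d(\ZZ)$, used in \cite{BLT} to show that amenability matters, satisfy the flexible criterion for $d\ge6$ by \cite{Th}. Nevertheless, both strengthenings are false.

\begin{thm}\label{thm:limits}~
\begin{enumerate}
\item Some graft on a free group is flexibly P-stable, and so satisfies \eqref{star}, but is not P-stable.
\item There is a finitely presented linear group that is not flexibly P-stable, although all of its IRSs are co-sofic.
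\end{enumerate}
\end{thm}

Here is the idea behind Theorem \ref{thm:graft}. Suppose that $P$ already acts exactly. We must change the action of $F$ at few points so that the cycles of $w_j$ match those of $c_j$. An edge of the Schreier graph is used by several cycles of the words $w_j$. Thus each repair damages other cycles, and without amenability the damage could spread through the whole graph. We first find a sparse set of edges whose removal leaves room for a repair on every cycle that it cuts. Into these edges we insert fixed finite $G$-sets, each carrying \emph{handles}. A handle lets us reconnect one cycle by a commutator while keeping the lengths of all the others. This produces the required cycles, together with a small surplus of cycles of bounded length. Linear algebra cancels the surplus.

The strategy of cutting and then completing goes back to Lazarovich, Levit and Minsky \cite{LLM}, who cut surfaces along geodesics. The linear algebra is in the spirit of Wise \cite{Wise} and Lazarovich--Levit \cite{LaL}.

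Sections \ref{sec:notation} and \ref{sec:defs} fix the language. Section \ref{sec:finite} supplies finite actions, Section \ref{sec:complete} contains the completion step, and Section \ref{sec:cut} the cutting step. Theorems \ref{thm:main} and \ref{thm:graft} are proved in Section \ref{sec:main}, and Theorems \ref{thm:examples} and \ref{thm:limits} in Section \ref{sec:appl}.

Our method needs a free product on one side of every infinite edge group. We do not know whether \eqref{star} characterizes flexible P-stability for amalgams of two amenable groups along an infinite subgroup.

\section{Notation and conventions}\label{sec:notation}

Groups act on the right. The normalized Hamming distance on $\Sym(X)$ is denoted by $d_X$. The notions of challenge and solution do not depend on the finite generating set, and we change it freely. In particular, challenges can be restricted to finitely generated subgroups.

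From Section \ref{sec:lines} to Proposition \ref{prop:main} we fix a graft \eqref{eq:graft} with $P$ residually finite, and a basis $A$ of $F$. Constants may depend on these data. After conjugating $w_j$ we write
\[
w_j=a_{j,0}\,p_{j,0}\,a_{j,1}\,p_{j,1}\cdots a_{j,l_j-1}\,p_{j,l_j-1},\qquad a_{j,s}\in A^{\pm1},\quad p_{j,s}\in P,\quad l_j\ge1.
\]
The index $s$ is read modulo $l_j$, and the word is cyclically reduced: if $p_{j,s}=1$ then $a_{j,s+1}\ne a_{j,s}^{-1}$. The pair $(j,s)$ is an \emph{occurrence} of the letter $a\in A$ if $a_{j,s}=a^{\pm1}$. Put $k=\sum_jl_j$. A letter with no occurrence appears in no relation, so we assume that there are no such letters.

\section{Definitions}\label{sec:defs}

\subsection{Challenges and invariant random subgroups}

A challenge $(X_n)$ is \emph{convergent} if the law of the stabilizer of a uniformly random point of $X_n$ converges. The limits of convergent challenges are exactly the IRSs of $\Gamma$ that are co-sofic in $\FF$ \cite[Lemmas 7.5 and 7.9]{BLT}.

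\begin{defn}
The group $\Gamma$ is \emph{rigid} if every convergent challenge whose limit is co-sofic in $\Gamma$ has a flexible solution.
\end{defn}

This is the flexible Benjamini--Schramm rigidity of \cite{BLM}. Finitely generated amenable groups are rigid, by \cite[Lemma 7.8 and Proposition 6.8]{BLT}.

\begin{lem}\label{lem:formal}~
\begin{enumerate}
\item If a convergent challenge has a flexible solution, then its limit is co-sofic in $\Gamma$. Hence flexibly P-stable groups satisfy \eqref{star}.
\item A rigid group satisfying \eqref{star} is flexibly P-stable.
\item Rigidity and flexible P-stability pass to free products and to free factors.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The stabilizers in $X_n$ and in $Y_n$ have the same limiting law.

(ii) A challenge with no flexible solution has a subsequence that stays uniformly far from all $\Gamma$-sets. By compactness we may take this subsequence to be convergent, contrary to the hypotheses.

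(iii) If a random subgroup $H$ of $\Gamma_1*\Gamma_2$ is co-sofic, then $H\cap\Gamma_i$ is co-sofic in $\Gamma_i$. Flexible solutions for the two factors, padded with fixed points to a common size, give one for the free product. Conversely, pull a challenge for $\Gamma_1$ back along the retraction $\Gamma_1*\Gamma_2\to\Gamma_1$. This preserves co-soficity of the limit, and a flexible solution restricts to $\Gamma_1$.
\end{proof}

\subsection{Partial actions and their lines}\label{sec:lines}

A \emph{$j$-graph} is a directed graph with all in-degrees and out-degrees at most one, whose vertices have \emph{phases} in $\ZZ/l_j$ that increase by one along each arrow. Embeddings of $j$-graphs preserve phases. The components of a finite $j$-graph are paths, called \emph{arcs}, and cycles, called \emph{circles}. An arc may be a single vertex. A path or circle with $\ell l_j$ arrows has \emph{degree} $\ell$. A finite $j$-graph is \emph{closed} if it has no arcs. A closed $j$-graph encodes a permutation, namely the first return map to phase $0$, and the degrees of its circles are the cycle lengths of this permutation.

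A \emph{partial $G$-set} is a $P$-set $Y$ with a partial injection $y\mapsto ya$ for each $a\in A$. Its \emph{edges} are the triples $(y,a,ya)$. Its \emph{orbit graph} has the $P$-orbits as vertices, joined by these edges. If $E$ is a set of edges, $Y-E$ is obtained by deleting them and keeping all points.

Let $L_j(Y)$ be the $j$-graph on $Y\times\ZZ/l_j$ with an arrow
\[
(y,s)\longrightarrow(y\,a_{j,s}\,p_{j,s},\ s+1)
\]
whenever $ya_{j,s}$ is defined. This arrow \emph{lies over} the edge that it uses. Over an edge with letter $a$ there is exactly one arrow for each occurrence of $a$, so at most $k$ in all. The components of the graphs $L_j(Y)$ are the \emph{lines} of $Y$. If $Y$ is a finite $G$-set, then $L_j(Y)$ is closed and encodes $w_j$.

A positive integer is \emph{$j$-admissible} if it divides the order of $c_j$ in some finite quotient of $P$. These integers are closed under divisors and least common multiples. They are unbounded, because $P$ is residually finite. A $j$-graph is \emph{admissible} if its circles have $j$-admissible degrees, and $Y$ is \emph{admissible} if every $L_j(Y)$ is. Every finite $\Gamma$-set is admissible.

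Reading the words forwards or backwards from an occurrence gives $2k$ periodic sequences
\begin{equation}\label{eq:seq}
(a_{j,s},\,p_{j,s},\,a_{j,s+1},\dots),\qquad(a_{j,s}^{-1},\,p_{j,s-1}^{-1},\,a_{j,s-1}^{-1},\dots).
\end{equation}
They describe the axes of the $w_j$ in the Bass--Serre tree of $G$, viewed as a multiple HNN extension of $P$ with trivial edge groups. They are pairwise distinct if and only if, whenever $g$ carries the axis of $w_i$ to that of $w_j$, we have $i=j$ and $g\in\langle w_i\rangle$. As edge stabilizers are trivial, this is equivalent to malnormality.

Fix a finite quotient $\bar P$ of $P$ that is injective on $\{1\}\cup\{p_{j,s}^{\pm1}\}$, and put $\bar G=\bar P*F$. Over $\bar P$ the words remain cyclically reduced and the sequences \eqref{eq:seq} remain distinct. So the $w_j$ generate a malnormal family in $\bar G$ too. Fix $b$ such that any two of the sequences differ, over $\bar P$, within their first $b$ terms. A partial $G$-set is \emph{free} if $P$ acts through a free action of $\bar P$. The lines of a free partial $G$-set never backtrack in its orbit graph.

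\section{Finite quotients and finite actions}\label{sec:finite}

Let $Y$ be a free partial $G$-set. Wherever an edge is missing, add one leading to a new free $\bar P$-orbit, and repeat. The result is a $\bar G$-set $\tilde Y$, whose orbit graph is that of $Y$ with trees attached. All circles of $\tilde Y$ are circles of $Y$.

\begin{lem}\label{lem:join}
Let $Y$ be a finite free partial $G$-set. Let $\alpha_i,\beta_i$ be arcs of $L_{j_i}(Y)$, with the $\alpha_i$ distinct and the $\beta_i$ distinct. Then there is a finite free $Y'\supseteq Y$ in which the end of each $\alpha_i$ is joined to the start of $\beta_i$ by a path $\gamma_i$ lying over new edges, and every new circle is a concatenation of paths $\alpha_i$ and $\gamma_i$.

The lengths of the $\gamma_i$ can be any integers that are compatible with the phases and exceed a bound depending only on the isomorphism types of the connected components of $Y$.
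\end{lem}

\begin{proof}
In $\tilde Y$, each of the two ends of each arc of $Y$ continues to a geodesic ray in the attached trees. A ray determines its starting point and its sequence \eqref{eq:seq}, so distinct ends give distinct rays. Hence there is $R\ge1$, depending only on the types of the components, such that the rays reach pairwise distinct orbits at depth $R$.

Add to $Y$ the first $R$ edges, with their orbits, of the ray leaving $\alpha_i$ and of the ray entering $\beta_i$. Join the two tips by a \emph{bridge}: a chain of more than $b$ new edges, through new free orbits, that continues to spell the periodic word $w_{j_i}$. This is possible for each length compatible with the phases, and it defines $Y'$ and $\gamma_i$.

A circle that avoids the bridges lies in $Y$, since it cannot backtrack. For the same reason, a circle that enters a bridge crosses all of it. By the choice of $b$, it then has the same index, direction and phase as $\gamma_i$, so it contains $\gamma_i$ and $\beta_i$. The ray leaving $\beta_i$ misses all the tips unless $\beta_i$ is some $\alpha_{i'}$. So $\beta_i=\alpha_{i'}$, the circle continues along $\gamma_{i'}$, and so on.
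\end{proof}

We use two known results.

\smallskip\noindent\textbf{Small cancellation.} Take a free product of finitely many groups, each finite or infinite cyclic. Let $\Delta$ be its quotient by finitely many relators satisfying $C'(1/6)$ over the free product. Then the factors embed in $\Delta$, and if $w^M$ is a relator with $w$ not a proper power, then $w$ has order $M$ in $\Delta$ \cite[Chapter V]{LS}. The group $\Delta$ is hyperbolic \cite{Pan} and acts properly and cocompactly on a CAT(0) cube complex \cite{MS}. Hence its quasiconvex subgroups are separable \cite{Agol,HW}. In particular it is residually finite.

\smallskip\noindent\textbf{Dehn filling.} Let $\{\langle w_j\rangle\}$ be a finite malnormal family of infinite cyclic subgroups of a hyperbolic group. Let $H$ be a quasiconvex subgroup and $\Phi$ a finite set disjoint from $H$. Suppose that the integers $M_j$ are sufficiently large, and that $gw_j^{M_j}g^{-1}\in H$ whenever $g\langle w_j\rangle g^{-1}\cap H\ne1$. Then, in the quotient by the relators $w_j^{M_j}$, the image of $H$ is quasiconvex and disjoint from the image of $\Phi$. See \cite[\S4]{AGM}, and the appendix to \cite{Agol} for groups with torsion.

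\begin{lem}\label{lem:extend}~
\begin{enumerate}
\item There is $M_0$ with the following property. Let $P'$ be a finite quotient of $P$ through which $P\to\bar P$ factors, and let $M_j\ge M_0$. Then $P'*F$ has a finite quotient in which $P'$ embeds and each $w_j$ has order $M_j$.
\item Every finite free admissible partial $G$-set is contained in a finite admissible $G$-set.
\item If $\ell$ is $j$-admissible, then $w_j$ has a cycle of length $\ell$ in some finite admissible $G$-set.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Regard $P'*F$ as the free product of $P'$ and the groups $\langle a\rangle$, $a\in A$. If $w_j=a^{\pm1}$, replace the factor $\langle a\rangle$ by $\ZZ/M_j$. The remaining $w_j$ are not conjugate into factors. Since the sequences \eqref{eq:seq} are distinct over $\bar P$, the pieces among the remaining relators $w_j^{M_j}$ have length bounded independently of $P'$ and of the large integers $M_j$. So $C'(1/6)$ holds when all $M_j$ are large, and residual finiteness gives the quotient.

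(ii) We may assume that the partial $G$-set $Y$ is connected. Then $\tilde Y=H\backslash\bar G$, where $H$ is finitely generated, and hence quasiconvex in the virtually free group $\bar G$. Let $Hg_1,\dots,Hg_n$ be the points of $Y$, and put $\Phi=\{g_ig_{i'}^{-1}:i\ne i'\}$. Let $M_j$ be a large $j$-admissible multiple of the degrees of all circles of $L_j(Y)$. These are all the circles of $L_j(\tilde Y)$, so the Dehn filling theorem applies.

The quotient $\Delta$ of $\bar G$ by the $w_j^{M_j}$ is a small cancellation group as in (i). Thus some finite-index subgroup $H'\le\Delta$ contains the image of $H$ and misses that of $\Phi$. The $G$-set $H'\backslash\Delta$ is admissible and contains $Y$.

(iii) Take a quotient as in (i), with each $M_i$ $i$-admissible and $\ell\mid M_j$, and act on the cosets of $\langle w_j^\ell\rangle$.
\end{proof}

For a finite $G$-set $Z$, define a vector $\partial Z$ by
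\[
(\partial Z)_{j,\ell}=\#\{\text{cycles of $w_j$ of length $\ell$}\}-\#\{\text{cycles of $c_j$ of length $\ell$}\}.
\]
The action of $G$ extends to $\Gamma$ exactly when $\partial Z=0$.

\begin{lem}\label{lem:balance}
For every $K$ there is $K'$ with the following property. If $Z$ is a finite admissible $G$-set and $\partial Z$ is supported on lengths $\ell\le K$, then there is a $G$-set $Z'$ with $\partial Z'=-\partial Z$ and $|Z'|\le K'\|\partial Z\|_1$.
\end{lem}

\begin{proof}
The vectors $\partial Z$ of finite admissible $G$-sets are closed under addition. We show that they form a group. Given $Z$, choose $P'$ as in Lemma \ref{lem:extend}(i) such that $P$ acts on $Z$ through $P'$, and such that the order $M_j$ of $c_j$ in $P'$ is at least $M_0$ and is divisible by the order of $w_j$ on $Z$. Let $Q$ be the image of $G$ in the product of $\Sym(Z)$ with the finite quotient given by that lemma.

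Both $w_j$ and $c_j$ have order $M_j$ in $Q$. So they are conjugate in $\Sym(Q)$, where $Q$ acts regularly, and $G\to Q$ extends to $\Gamma\to\Sym(Q)$. The induced set $Z\times_Q\Sym(Q)$ is therefore a finite $\Gamma$-set containing $Z$ as a $G$-subset. The complement of $Z$ is admissible and has vector $-\partial Z$.

The elements of our group supported on $\ell\le K$ form a subgroup of $\ZZ^{rK}$. Choose a basis of it, and realize each basis vector and its negative by a fixed $G$-set. The coordinates of a vector in this basis are bounded linearly in its norm, which proves the lemma.
\end{proof}

\section{Handles and the completion of partial actions}\label{sec:complete}

For each $j$ we construct a finite free admissible partial $G$-set $H_j$. Start with four edges $e_1,\dots,e_4$ bearing the letter of $a_{j,0}$, with their endpoints in eight different free $\bar P$-orbits. Each arrow over these edges is an arc by itself. Apply Lemma \ref{lem:join} as follows.
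\begin{itemize}
\item For the occurrence $(j,0)$, join the arrows over $e_1,e_2,e_3,e_4$, in this order, into a path. Call this path the \emph{spine}, and its first vertex the \emph{mark}.
\item For every other occurrence of the letter, join the arrows over $e_1$ and $e_3$ into a circle of admissible degree. Do the same for $e_2$ and $e_4$. Call these the \emph{side circles}.
\end{itemize}
The spine is part of an arc of $H_j$, and the mark has phase $0$. A \emph{$j$-handle} in a $G$-set is an embedded copy of $H_j$.

Let $T$ be a set of disjoint $j$-handles in a finite $G$-set $Z$. Their marks divide the circles of $L_j(Z)$ that contain marks into paths, which we call \emph{links}. Each link begins with a spine, so the links are indexed by $T$.

\begin{lem}\label{lem:switch}
Suppose that the links form $u$ circles. Consider any other arrangement of the links into $v$ circles, with $v\equiv u\pmod2$. This arrangement can be realized by redirecting only the edges $e_i$ of the handles in $T$. Each link keeps its length and is unchanged outside its spine, the side circles are replaced by circles of the same degrees, and all other circles are unchanged.
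\end{lem}

\begin{proof}
Let $\nu,\nu'\in\Sym(T)$ send each link to its successor in the old and the new arrangement. Then $\nu^{-1}\nu'$ is even. By Ore's theorem \cite{Ore} it equals $\alpha\beta\alpha^{-1}\beta^{-1}$ for some $\alpha,\beta\in\Sym(T)$. Put $(\alpha_1,\dots,\alpha_4)=(\alpha,\beta,\alpha^{-1},\beta^{-1})$.

Orient the $e_i$ along the spine, and redirect the edge $e_i$ of the handle $h$ to the endpoint of $e_i$ in the handle $h\alpha_i$. A line entering the spine of $h$ now leaves from the spine of $h\nu^{-1}\nu'$, after the same number of arrows. So the new successor map is $\nu'$.

A side circle crosses $e_1$ and $e_3$, or $e_2$ and $e_4$, once each and in the same direction. The two permutations cancel, so it closes up after the same number of arrows as before. No other arrows lie over the $e_i$.
\end{proof}

Next we fix finitely many finite admissible $G$-sets, called \emph{tiles}. Choose a large integer $d$, put $g_0=2d(d+1)$, and then choose large $j$-admissible integers $N_j\ge g_0$.
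\begin{itemize}
\item For each $a\in A$, a \emph{plug}. Take one edge with letter $a$ between two free orbits, and a disjoint copy of $H_j$ for each occurrence $(j,s)$ of $a$. Join each arrow over the edge to the arc containing the corresponding spine, forming a circle of degree $N_j$.
\item For each $j$ and each expression of $N_j$ as a sum of terms $d$ and $d+1$, a \emph{reservoir}. Take one copy of $H_j$ for each term, and join their spines into a circle whose links have these degrees.
\item For each $j$ and each $j$-admissible $\ell<g_0$, a $G$-set from Lemma \ref{lem:extend}(iii).
\end{itemize}
In the first two cases we make the joins by Lemma \ref{lem:join} and then extend to a $G$-set by Lemma \ref{lem:extend}(ii). The bound in Lemma \ref{lem:join} does not depend on the number of copies of $H_j$, so $d$ can indeed be chosen before the $N_j$. Put
\[
D=\max_j\,l_j(2N_j+g_0).
\]

\begin{lem}\label{lem:refine}
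Any two partitions of an integer $g$ into parts of size at least $g_0$ can be refined to the same multiset of parts $d$ and $d+1$.
\end{lem}

\begin{proof}
A part $q$ can be split using exactly $v$ parts $d+1$ if and only if $v\equiv q\pmod d$ and $0\le v\le q/(d+1)$. Since $q\ge g_0$, there are such $v$ on both sides of $q/(2d+2)$. Summing over either partition, the possible totals form a progression with difference $d$, congruent to $g$, with terms on both sides of $g/(2d+2)$. The two progressions therefore share a term.
\end{proof}

\begin{defn}
A \emph{plan} consists of a finite $G$-set $X$, a set $E$ of its edges, and for each $j$ an embedding of $L_j(X-E)$ in a closed admissible $j$-graph $\Sigma_j$. We require that the path in $\Sigma_j$ from the end of each arc to the start of the next has at least $D$ arrows. The \emph{cost} of the plan is the number of arrows of $\bigsqcup_j\Sigma_j$ outside the images of these embeddings.
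\end{defn}

\begin{prop}\label{prop:complete}
There is $K$ such that, for every plan of cost $m$, there is a finite admissible $G$-set $X'\supseteq X-E$ with the following properties.
\begin{enumerate}
\item $X'\setminus X$ has at most $K(m+1)$ points, and its $P$-orbits have size at most $K$.
\item The inclusion $L_j(X-E)\subseteq L_j(X')$ extends to an embedding of $\Sigma_j$, and all other circles of $L_j(X')$ have degree at most $K$.
\end{enumerate}
\end{prop}

\begin{proof}
For each edge $x\to xa$ in $E$, add a plug, with distinguished edge $z\to za$. Replace these two edges by $x\to za$ and $z\to xa$. Each arrow of $L_j(X)$ over $E$ is thereby replaced by a path of $N_jl_j+1$ arrows through one mark. Thus every arc of $L_j(X-E)$ lies in a link of its own, which extends it by at most $N_jl_j$ arrows at each end.

Lay these links in $\Sigma_j$, extending the given positions of the arcs. By the choice of $D$, they are disjoint and the gaps between them are paths of degree at least $g_0$. Call a circle of $\Sigma_j$ \emph{empty} if it misses $L_j(X-E)$, and \emph{small} if it is empty and has degree less than $g_0$. Define:
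\begin{itemize}
\item $g_j$, the total degree of the gaps and of the empty circles that are not small;
\item $u_j$, the number of circles of $L_j(X)$ that pass over $E$;
\item $v_j$, the number of circles of $\Sigma_j$ that are neither small nor circles of $L_j(X-E)$.
\end{itemize}
Put $o_j=g_j+N_j(u_j-v_j)\in\ZZ/2N_j$.

Suppose first that all $o_j$ vanish. Then $N_j$ divides $g_j$. By Lemma \ref{lem:refine} we can add $g_j/N_j$ reservoirs whose links exactly fill the gaps and the empty circles that are not small. The links now form $u_j+g_j/N_j$ circles, and we want them to form $v_j$ circles. These numbers have the same parity, so Lemma \ref{lem:switch} realizes the arrangement. The rearrangements for different $j$ do not interfere, because side circles carry no marks. Finally, add a tile of the third kind for each small circle.

This embeds $\Sigma_j$ as required. Every other circle has the degree of a circle in a tile. The number of arcs equals the number of arrows over $E$, so $|E|\le m$. Hence at most $3m$ tiles were used, and (i) and (ii) follow.

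In general, note that $o=(o_j)_j$ is additive under disjoint unions of plans and takes finitely many values. For each value that occurs, fix once and for all a plan having it. Add to the given plan $2N_1\cdots N_r-1$ copies of the fixed plan with the same value. The union has $o=0$. The added points and circles are bounded in number and size, and are absorbed in $K$.
\end{proof}

\section{Cutting the lines}\label{sec:cut}

A plan needs room between consecutive arcs. We make room by discarding some arcs, and the next lemma ensures that little is discarded.

\begin{lem}\label{lem:cut}
For all $k,D\ge1$ and $0<\eta<1$ there is $\delta_0>0$ with the following property. Let $\calL$ be a disjoint union of circles with $n$ arrows in total, and let the arrows be partitioned into classes of size at most $k$. Let $B$ be a union of classes with $|B|\le\delta_0n$. Then there are a union of classes $E\supseteq B$ and a family of components of $\calL-E$, called \emph{kept}, such that:
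\begin{enumerate}
\item all circles of $\calL-E$ are kept, and every kept arc contains an arrow;
\item at most $\eta n$ arrows of $\calL$ lie outside the kept components;
\item the path in $\calL$ from the end of a kept arc to the start of the next has at least $D$ arrows.
\end{enumerate}
\end{lem}

\begin{proof}
Put $p=\eta/9$, choose integers $L\ge2kD/p^{k+1}$ and $R\ge8Lk^2/p^{2k+1}$, and put $\delta_0=p/(8R)$.

A circle with fewer than $L$ arrows is a \emph{short block}. Divide each other circle into \emph{long blocks} of between $L$ and $2L$ consecutive arrows. Separately, divide each circle with at least $R$ arrows into \emph{windows} of between $R$ and $2R$ consecutive arrows.

Select each block independently with probability $p$. Let $U$ be the union of the selected blocks, and $E_0$ the union of the classes contained in $U$. An arrow lies in $E_0$ with probability at least $p^k$. This event is independent of the corresponding event for all but at most $2Lk^2$ arrows. Call a window $W$ \emph{poor} if $|W\cap E_0|<p^k|W|/2$. By Chebyshev's inequality,
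\[
\Pr(W\text{ is poor})\le\frac{2Lk^2|W|}{(p^k|W|/2)^2}\le p.
\]
Fix an outcome in which $|U|$ plus the total length of the poor windows is at most $2pn$.

Now prune $E_0$. As long as some long block contains at least one but fewer than $D$ arrows of the current set, delete the classes of these arrows. Each long block is treated at most once, so at most $kDn/L\le p^{k+1}n/2$ arrows are deleted. Let $E_1$ be what remains. Every long block meeting $E_1$ contains at least $D$ of its arrows. A window $W$ that misses $E_1$ and is not poor has lost at least $p^k|W|/2$ arrows. So the windows missing $E_1$ have total length at most $3pn$.

A \emph{run} is a maximal interval, or a whole circle, made of blocks that miss $E_1$. The arrows outside the runs lie in $U$, so there are at most $2pn$ of them. A run of length at least $8R$ is at least half covered by windows contained in it, so such runs have total length at most $6pn$. The shorter runs that meet $B$ have total length at most $8R\delta_0n=pn$.

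Put $E=E_1\cup B$, and keep the components of $\calL-E$ that contain a run missing $B$. Then (i) and (ii) hold. A run that is an interval is followed by a long block meeting $E_1$. All arrows of $E_1$ in that block lie between the kept arc containing the run and the next kept arc. This gives (iii).
\end{proof}

\section{The main theorem}\label{sec:main}

\begin{prop}\label{prop:main}
For every $\epsilon>0$ there is $\delta>0$ with the following property. Let $X$ be a finite $G$-set, and let $\tau_j\in\Sym(X)$ satisfy $d_X(\tau_j^{-1}w_j\tau_j,c_j)\le\delta$ for all $j$. Then there is a $\Gamma$-set $X''$, containing $X$ as a $P$-subset, with $|X''|\le(1+\epsilon)|X|$. In it, each $a\in A$ acts as before, and each $t_j$ acts as $\tau_j$, at all but $\epsilon|X|$ points of $X$.
\end{prop}

\begin{proof}
Let $\eta>0$ be small. Constants implied by $O(\cdot)$ are independent of $\eta$. We may assume that $|X|$ is as large as we like in terms of $\eta$, since the relations hold exactly when $\delta<1/|X|$.

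\emph{Cutting.} Put $\sigma_j=\tau_jc_j\tau_j^{-1}$. For each $x$ with $xw_j\ne x\sigma_j$, call the last of the $l_j$ arrows from $(x,0)$ to $(xw_j,0)$ \emph{faulty}, and redirect it to $(x\sigma_j,0)$. This turns $L_j(X)$ into a closed admissible $j$-graph $\Sigma_j^0$ encoding $\sigma_j$.

Let $\calL=\bigsqcup_jL_j(X)$. It has $n=k|X|$ arrows. Put two arrows in the same class if they lie over the same edge, and identify unions of classes with sets of edges. Let $B$ be the union of the classes of the following arrows:
\begin{itemize}
\item each faulty arrow, and the $D$ arrows preceding it;
\item at most $2n/\lambda$ arrows whose removal divides the circles longer than $\lambda$ into paths of length at most $\lambda$.
\end{itemize}
For $\lambda$ large and $\delta$ small in terms of $\eta$, Lemma \ref{lem:cut} applies and gives a set $E$.

The kept components of $L_j(X-E)$ contain no faulty arrow, so they lie in $\Sigma_j^0$. The last arrow of a kept arc is not in $B$, so none of the next $D$ arrows is faulty. Hence consecutive kept arcs are at least $D$ arrows apart in $\Sigma_j^0$ as well.

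\emph{Making a plan.} The other components are arcs of lengths $q\le\lambda$. Each is followed by an arrow over $E$, so $\sum(q+1)\le\eta n$. Choose a finite quotient of $P$ in which every $c_j$ has order at least $2(\lambda+D+k)$. Let $V$ be the smallest union of copies of its regular action with $|V|\ge2(D+k)\eta n$. Since $X$ is large, $|V|=O(\eta n)$.

Let $\Sigma_j^1$ be a closed $j$-graph encoding $c_j$ on $V$. Allot to each discarded arc of length $q$ a path of $q+D+k$ arrows in $\Sigma_j^1$. This is enough to place the arc in the correct phase and leave $D$ arrows after it. The paths can be chosen without common arrows, because greedy packing fills more than half of a circle before moving to the next.

Let $F$ act trivially on $V$, and let $E_V$ be the set of all edges of $V$. Then $L_j(V-E_V)$ consists of isolated vertices. Place each in its own circle of degree $N_j'$, where $N_j'\ge D$ is a fixed $j$-admissible integer. Let $\Sigma_j^2$ be the union of these circles.

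We have constructed a plan for $X\sqcup V$ and $E\cup E_V$, with $\Sigma_j=\Sigma_j^0\sqcup\Sigma_j^1\sqcup\Sigma_j^2$. Its cost is $O(\eta n)$. Let $X'$ be the $G$-set given by Proposition \ref{prop:complete}. Then $|X'\setminus X|=O(\eta n)$.

\emph{Balancing.} The cycles of $w_j$ coming from $\Sigma_j^0\sqcup\Sigma_j^1$ have the same lengths as the cycles of $c_j$ on $X\sqcup V$. The remaining cycles of $w_j$ and of $c_j$ on $X'$ cover $O(\eta n)$ points, and their lengths are bounded independently of $\eta$. By Lemma \ref{lem:balance}, adding a $G$-set of size $O(\eta n)$ gives a $G$-set $X''$ with $\partial X''=0$.

The embedding of $\Sigma_j^0$ gives an injection $\theta_j\colon X\to X''$ with $\sigma_j\theta_j=\theta_jw_j$. It fixes $x$ whenever $(x,0)$ lies in a kept component, so it fixes all but $\eta n$ points. Define $t_j$ on $X\theta_j$ by $x\theta_jt_j=x\tau_j$. On this set $w_jt_j=t_jc_j$, since
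\[
x\theta_jw_jt_j=x\sigma_j\tau_j=x\tau_jc_j=x\theta_jt_jc_j.
\]
As $\partial X''=0$, the permutation $w_j$ on $X''\setminus X\theta_j$ has the same cycle type as $c_j$ on $X''\setminus X$. So $t_j$ extends to a permutation conjugating $w_j$ to $c_j$. On $X$, the letters of $A$ have changed only along $E$. Taking $\eta$ small completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graft}]
A flexible solution for $\Gamma$ restricts to one for $P$. Conversely, let $(X_n)$ be a challenge for $\Gamma$, and let $(Y_n)$ be a flexible solution of its restriction to $P$. Extend the letters of $A$ and the $t_j$ by the identity on $Y_n\setminus X_n$. Then $Y_n$ is a $G$-set, and each relation $t_j^{-1}w_jt_j=c_j$ fails at $o(|Y_n|)$ points. Apply Proposition \ref{prop:main}.
\end{proof}

For finite edge groups only the balancing step is needed; compare \cite{LaL}.

\begin{lem}\label{lem:finiteHNN}
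Theorem \ref{thm:graft} also holds for an HNN extension $\Gamma$ of $P$ along an isomorphism $\phi\colon C\to C'$ of finite subgroups.
\end{lem}

\begin{proof}
As above, we may start with a $P$-set $X$ and a permutation $\tau$ which is $\phi$-equivariant on a $C$-invariant subset $X_0$ containing almost all points. For a finite $P$-set $Z$, let $\partial Z$ now record the multiplicity of each transitive $C$-set in $Z$, minus its multiplicity when $C$ acts through $\phi$. Then $\|\partial X\|_1\le2|X\setminus X_0|$.

Any finite action of $P$ factors through a finite quotient $Q$ in which $C$ and $C'$ embed, and $\phi$ is realized by a conjugation in $\Sym(Q)$. The proof of Lemma \ref{lem:balance} therefore gives a $P$-set $Z'$ of size $O(|X\setminus X_0|)$ with $\partial(X\sqcup Z')=0$. Now $\tau|_{X_0}$ extends to a $\phi$-equivariant permutation of $X\sqcup Z'$.
\end{proof}

The next theorem contains Theorem \ref{thm:main}.

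\begin{thm}\label{thm:full}
Let $\Gamma\in\calT$.
\begin{enumerate}
\item If $\Gamma$ is residually finite, then a convergent challenge has a flexible solution if and only if its limit is co-sofic in $\Gamma$.
\item $\Gamma$ is flexibly P-stable if and only if it satisfies \eqref{star}.
\end{enumerate}
\end{thm}

\begin{proof}
Both ``only if'' statements are Lemma \ref{lem:formal}(i).

(i) We show by induction on the construction of $\Gamma$ that it is rigid if it is residually finite. Amenable groups are rigid. Residual finiteness passes to subgroups and from $\Gamma$ to $\Gamma*\ZZ$. So Lemma \ref{lem:formal}(iii) handles free products and the removal of a factor $\ZZ$.

Suppose that $\Gamma$ is a graft on $P$, or an HNN extension of $P$ along finite subgroups. Then $P$ is residually finite, and rigid by induction. If a challenge has a co-sofic limit $H$, then its restriction to $P$ has the co-sofic limit $H\cap P$, and so has a flexible solution. Theorem \ref{thm:graft} or Lemma \ref{lem:finiteHNN} completes the step.

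(ii) Soficity passes to subgroups, free products, and HNN extensions along amenable subgroups \cite{ES,Pau}. So $\Gamma$ is sofic, which means that its trivial subgroup is co-sofic in $\FF$. By \eqref{star} it is co-sofic in $\Gamma$. Thus each non-trivial element lies outside some finite-index subgroup, and $\Gamma$ is residually finite. Apply (i) and Lemma \ref{lem:formal}(ii).
\end{proof}

The same argument gives a local-to-global principle for co-soficity.

\begin{cor}
Let $\Gamma$ be a graft on a residually finite group $P\in\calT$. Let $H$ be an IRS of $\Gamma$ that is co-sofic in $\FF$. Then $H$ is co-sofic in $\Gamma$ if and only if $H\cap P$ is co-sofic in $P$.
\end{cor}

\begin{proof}
One direction is immediate. For the other, take a challenge with limit $H$. Apply Theorem \ref{thm:full}(i) to $P$, then Theorem \ref{thm:graft} and Lemma \ref{lem:formal}(i).
\end{proof}

\section{Applications and limits of the main theorem}\label{sec:appl}

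\subsection{Graphs of groups}

Given a finite graph of groups with fundamental group $\Gamma$, take the free product of the vertex groups and adjoin a stable letter for \emph{every} edge. The resulting group is $\Gamma*F_m$ for some $m\geq 0$. By Lemma \ref{lem:formal}(iii), it is flexibly P-stable exactly when $\Gamma$ is.

\begin{proof}[Proof of Theorem \ref{thm:examples}(i)]
In each vertex group, choose generators $w_j$ for representatives of the conjugacy classes of maximal cyclic subgroups containing non-trivial edge groups. For each $j$ add a vertex with group $\langle c_j\rangle\cong\ZZ$, and an edge identifying $c_j$ with $w_j$. Reattach the original edges with non-trivial group to these new vertices. This does not change $\Gamma$.

Collapse each connected component of the subgraph spanned by the new vertices. The collapsed vertices carry generalized Baumslag--Solitar groups $P_1,\dots,P_q$, that is, fundamental groups of finite graphs of infinite cyclic groups. Now $\Gamma*F_m$ is a graft on $P=P_1*\dots*P_q$, in which each $w_j$ lies in $F$ and each $c_j$ lies in some $P_i$.

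Suppose that all $P_i$ are amenable. Each is then $\ZZ$ or some $\BS(1,n)$, so it is residually finite and P-stable \cite[Theorem 1.2]{BLT}. By Theorem \ref{thm:graft}, $\Gamma$ is flexibly P-stable.

To see that $\Gamma$ contains no $F_2\times\ZZ$ in this case, use the Bass--Serre tree of the collapsed graph. By malnormality, a non-trivial element fixes at most one edge at each of the original free vertices. Its fixed set therefore has diameter at most two. So its centralizer either fixes a vertex or acts faithfully on an axis. A copy of $F_2\times\ZZ$ would thus lie in a free or amenable vertex group, which is impossible.

Suppose instead that $P_1$ is not amenable. The kernel of its modular homomorphism to $\mathbb Q^\times$ contains a free group of rank two. This free group centralizes a non-trivial power of a vertex generator, so $F_2\times\ZZ\le P_1\le\Gamma$.

Moreover, the sofic group $P_1$ has a sofic approximation $(X_n)$ with no flexible solution. If $P_1$ is not residually finite, any sofic approximation will do, by Lemma \ref{lem:formal}(i). Otherwise $P_1$ is virtually $F_l\times\ZZ$ with $l\ge2$ \cite{Lev}, and such an approximation exists by \cite[Theorem C]{Io}.

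Put sofic approximations of $F$ and of the other $P_i$ on the same sets $X_n$. This is possible because $|X_n|\to\infty$. Each $w_j$ and each $c_j$ then has $o(|X_n|)$ cycles, so it is at distance $o(1)$ from a single cycle. Hence the $t_j$ can be chosen to give a challenge for $\Gamma*F_m$. This challenge has no flexible solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}(ii)]
Take $P=A_1*A_2*B$ and $F=\langle x\rangle$. The automorphism of $P*F$ that conjugates $A_2$ by $x$, and fixes the other factors, takes $w$ to an element $w'$ that is not conjugate into $P$. The graft defined by $w'$ and $c$ is the free product of the given amalgam with $F_2$. Apply Theorem \ref{thm:graft} and Lemma \ref{lem:formal}(iii).
\end{proof}

\subsection{Flexibility is necessary}

Fix a finite presentation $\Lambda=\SL_3(\ZZ)=\langle S\mid\mathcal R\rangle$ with non-trivial relators, and let $P$ be the free group on $S$. For a $P$-set $Y$, let $\Def(Y)$ be the set of points moved by some element of $\mathcal R$. We need a quantitative form of the argument of \cite{BL}. Smoothing an almost isomorphism by means of property (T) is an idea of Kun and Thom \cite{KT}.

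\begin{lem}\label{lem:T}
There are $\epsilon_0,C>0$ with the following property. Let $X$ be a finite transitive $\Lambda$-set, and let a subset $Y\subseteq X$ carry an action of $P$. Suppose that the two actions of each $s\in S$ agree at $(1-\epsilon_0)|X|$ or more points of $Y$. Then $|X\setminus Y|\le C|\Def(Y)|$.
\end{lem}

\begin{proof}
Put $\Delta=\sum_{s\in S}(1-s)^*(1-s)$. By Ozawa's characterization of property (T) \cite{Oz}, there is $\kappa>0$ such that $\Delta^2-\kappa\Delta$ is a finite sum of elements $\xi^*\xi$ in $\RR\Lambda$. In $\RR P$ the same identity holds up to a fixed linear combination of terms $g(\rho-1)h$ with $\rho\in\mathcal R$.

Fix any $\gamma>|\Def(Y)|$, and let $P$ act diagonally on $\ell^2(X\times Y)$. Suppose that $f,f'\ge0$ have all row and column sums at most one. Then $|\langle(\rho-1)f,f'\rangle|\le\gamma$, because $(\rho-1)f$ is bounded by one and supported on $X\times\Def(Y)$. Consequently, for a constant $C_1>0$,
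\[
\|\Delta f\|^2\ge\kappa\langle\Delta f,f\rangle-C_1\gamma .
\]

Let $f_0$ be the indicator of the diagonal, and put $f_t=\exp(-t\Delta)f_0$ and $e(t)=\langle\Delta f_t,f_t\rangle$. Each $f_t$ is an average of translates of $f_0$, so the inequality applies to it. Thus $e'=-2\|\Delta f_t\|^2\le-\kappa e$ as long as $e\ge2C_1\gamma/\kappa$. Stop at the first time when $e\le2C_1\gamma/\kappa$, and call the resulting function $f$. We have $\frac{d}{dt}\|f_t\|^2=-2e(t)$ and $e(0)\le2|S|\epsilon_0|X|$. Hence, for small $\epsilon_0$,
\[
\|f\|^2\ge|Y|-2e(0)/\kappa\ge0.9|X|.
\]

Put $\psi(x)=\|f(x,\cdot)\|_2\le1$. Its mean $\bar\psi$ is at least $0.9$. The triangle inequality gives $\langle\Delta\psi,\psi\rangle\le\langle\Delta f,f\rangle$, and the spectral gap of $X$ then gives $\|\psi-\bar\psi\|^2\le2C_1\gamma/\kappa^2$.

If $\psi(x)>3/4$, then $f(x,y)>1/2$ for some $y$, and each $y$ serves at most one $x$. So $\psi\le3/4$ at $|X\setminus Y|$ or more points. Therefore $(0.15)^2|X\setminus Y|\le2C_1\gamma/\kappa^2$.
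\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limits}(i)]
Let $R$ be a large integer. List the elements $g\rho g^{-1}$, with $\rho\in\mathcal R$ and $g\in P$ of length at most $R$, as $h_1,\dots,h_q$. Let $\mathcal U$ be the set of non-trivial elements among the $2^q$ products $h_1^{\epsilon_1}\cdots h_q^{\epsilon_q}$ with $\epsilon_i\in\{0,1\}$. Fix $\rho_0\in\mathcal R$.

Let $F$ be free on letters $a_u,b_u$ for $u\in\mathcal U$. Let $\Gamma$ be the graft on $P$ that conjugates
\[
a_u\text{ to }\rho_0,\qquad b_u\text{ to }\rho_0,\qquad a_ub_u\text{ to }u\qquad(u\in\mathcal U).
\]
It is flexibly P-stable by Theorem \ref{thm:graft}.

Let $Y$ be a finite $\Gamma$-set, and put $\beta=|\Def(Y)|$. Each $u\in\mathcal U$ is a product of two conjugates of $\rho_0$, so it moves at most $2\beta$ points. Let $W_i$ be the $i$-neighbourhood of $\Def(Y)$ with respect to $S$. A point of $W_R$ is moved by some $h_i$, and hence by at least half of the $2^q$ products. Indeed, take the last $h_i$ that moves it; of two products differing only in $\epsilon_i$, at most one fixes it. (This is the random subproduct lemma of \cite{BLS}.) Therefore $|W_R|\le4\beta$, and there is $i<R$ with $|W_{i+1}\setminus W_i|\le4\beta/R$.

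Restrict the generators in $S$ to $Y'=Y\setminus W_i$, and complete them arbitrarily to permutations of $Y'$. This introduces $O(\beta/R)$ new edges. A relator can fail at a point of $Y'$ only if its path uses one of them. So $|\Def(Y')|\le C_2\beta/R$, with $C_2$ independent of $R$. We take $R\ge CC_2$.

Now take finite transitive $\Lambda$-sets $X_n$ with $|X_n|\to\infty$. Remove one point from each, letting the generators in $S$ skip it, and let the other generators of $\Gamma$ act trivially. This is a challenge for $\Gamma$. If $\Gamma$ were P-stable, it would have a solution $Y_n$ with $|Y_n|=|X_n|-1$. Then $\beta=|\Def(Y_n)|=o(|X_n|)$, so Lemma \ref{lem:T} applies to $Y_n'\subseteq X_n$ for large $n$. It gives
\[
\beta+1\le|X_n\setminus Y_n'|\le CC_2\beta/R\le\beta,
\]
a contradiction.
\end{proof}

\subsection{The criterion fails for general groups}

Keep $\Lambda=\SL_3(\ZZ)$, and put $V=\ZZ[1/2]^3$ and $\Gamma=V\rtimes(\Lambda\times\langle t\rangle)$, where $t$ acts as multiplication by $2$. This group, and the use of layers shifted by $t$, come from Pinke's work on instability in finite actions \cite{Pi}. We give a short proof of the instability that we need, and then examine the IRSs.

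\begin{proof}[Proof of Theorem \ref{thm:limits}(ii)]
The linear group $\Gamma$ is the ascending HNN extension of $\Pi=\ZZ^3\rtimes\Lambda$ along $\phi(v,g)=(2v,g)$. So it is finitely presented and residually finite.

For $1\le i\le n$, let $X_{n,i}$ consist of $8^{n-i}$ copies of the regular action of $\Pi_i=(\ZZ/2^i)^3\rtimes\SL_3(\ZZ/2^n)$. The map $\phi$ embeds $\Pi_i$ in $\Pi_{i+1}$ with index $8$. Hence there are $\phi$-equivariant bijections $X_{n,i}\to X_{n,i+1}$. Let $t$ act by these and by any bijection $X_{n,n}\to X_{n,1}$. Then $X_n=\bigsqcup_iX_{n,i}$ is a challenge for $\Gamma$ on which $\Pi$ acts exactly.

Suppose that $(Y_n)$ is a flexible solution. Extend the original action of $\Pi$ trivially to $Y_n$. We get two actions of $\Pi$ on $Y_n$ that are close on generators. The group $\Pi$ has property (T). Applying it to the indicator of the diagonal in $\ell^2(Y_n\times Y_n)$, we see that the two actions are at distance $o(1)$ uniformly on $\Pi$. But $v=(1,0,0)$ is conjugate to $2v$ in $\Gamma$, so it has some odd order $q$ on $Y_n$. The element $qv$ acts trivially on the $\Gamma$-set $Y_n$ and has no fixed point in $X_n$. This is a contradiction.

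Now let $H$ be an IRS of $\Gamma$. We show that $H$ is almost surely profinitely closed. Then $H$ is the limit of the finite-index IRSs $H\Gamma_n$, where $(\Gamma_n)$ is a cofinal chain of finite-index normal subgroups, so it is co-sofic.

We use the following observation, valid in any countable group with a normal subgroup $N$. Almost surely on the event $H\cap N=1$, every element of $H$ has finitely many $N$-conjugates. Indeed, on this event $H$ contains at most one $N$-conjugate of a given element, and all of them are equally likely.

For $v\in V$, the event $v\in H$ implies the event $2v\in H$, and they have the same probability. So $H\cap V$ is almost surely a $\ZZ[1/2]$-submodule. There are only countably many submodules, so it almost surely has a finite $\Lambda$-orbit. Finite-index subgroups of $\Lambda$ act irreducibly on $\mathbb Q^3$. Hence either $H\cap V=0$, or $H\supseteq qV$ for some odd $q\ge3$. In the first case the observation gives $H=1$, which is closed.

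In the second case, condition on $H\supseteq qV$ and work in $\Gamma/qV$. Let $\Lambda(q)$ be the principal congruence subgroup of level $q$. Every finite-index normal subgroup of $\Lambda$ contained in $\Lambda(q)$ is normal in $\Gamma/qV$, with virtually cyclic quotient. So every subgroup containing one of these is closed.

By the Stuck--Zimmer theorem \cite{SZ}, the IRS $H\cap\Lambda(q)$ of $\Lambda$ is almost surely trivial or of finite index. If it has finite index, then $H$ is closed. If it is trivial, the observation shows that $H$ projects trivially to $\Lambda$, since non-trivial elements of $\Lambda$ have infinitely many $\Lambda(q)$-conjugates. Then $H=\bigcap_iH\Lambda(q^i)$ is again closed.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

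\bibitem{AGM} I. Agol, D. Groves and J. Manning, \emph{Residual finiteness, QCERF and fillings of hyperbolic groups}, Geom. Topol. 13 (2009).

\bibitem{AP} G. Arzhantseva and L. P\u{a}unescu, \emph{Almost commuting permutations are near commuting permutations}, J. Funct. Anal. 269 (2015).

\bibitem{BLS} L. Babai, E. Luks and \'A. Seress, \emph{Fast management of permutation groups I}, SIAM J. Comput. 26 (1997).

\bibitem{BL} O. Becker and A. Lubotzky, \emph{Group stability and Property (T)}, J. Funct. Anal. 278 (2020).

\bibitem{BLM} O. Becker, A. Lubotzky and J. Mosheiff, \emph{Testability in group theory}, arXiv:2204.04539.

\bibitem{BLT} O. Becker, A. Lubotzky and A. Thom, \emph{Stability and invariant random subgroups}, Duke Math. J. 168 (2019); arXiv:1801.08381.

\bibitem{BCLV} L. Bowen, M. Chapman, A. Lubotzky and T. Vidick, \emph{The Aldous--Lyons conjecture I}, arXiv:2408.00110; L. Bowen, M. Chapman and T. Vidick, \emph{The Aldous--Lyons conjecture II}, arXiv:2501.00173.

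\bibitem{Br} H. Bradford, \emph{Local permutation stability}, arXiv:2211.15249.

\bibitem{ES} G. Elek and E. Szab\'o, \emph{Sofic representations of amenable groups}, Proc. Amer. Math. Soc. 139 (2011).

\bibitem{GR} L. Glebsky and L. M. Rivera, \emph{Almost solutions of equations in permutations}, Taiwanese J. Math. 13 (2009).

\bibitem{HW} F. Haglund and D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem{Io} A. Ioana, \emph{Stability for product groups and property $(\tau)$}, J. Funct. Anal. 279 (2020); arXiv:1909.00282.

\bibitem{KT} G. Kun and A. Thom, \emph{Inapproximability of actions and Kazhdan's property (T)}, arXiv:1901.03963.

\bibitem{LaL} N. Lazarovich and A. Levit, \emph{Virtually free groups are stable in permutations}, Groups Geom. Dyn. 17 (2023).

\bibitem{LLM} N. Lazarovich, A. Levit and Y. Minsky, \emph{Surface groups are flexibly stable}, J. Eur. Math. Soc. 27.

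\bibitem{LeL} A. Levit and A. Lubotzky, \emph{Infinitely presented permutation stable groups and invariant random subgroups of metabelian groups}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem{Lev} G. Levitt, \emph{Quotients and subgroups of Baumslag--Solitar groups}, J. Group Theory 18 (2015).

\bibitem{LS} R. Lyndon and P. Schupp, \emph{Combinatorial Group Theory}, Springer, 1977.

\bibitem{MS} A. Martin and M. Steenbock, \emph{A combination theorem for cubulation in small cancellation theory over free products}, Ann. Inst. Fourier 67 (2017).

\bibitem{Ore} O. Ore, \emph{Some remarks on commutators}, Proc. Amer. Math. Soc. 2 (1951).

\bibitem{Oz} N. Ozawa, \emph{Noncommutative real algebraic geometry of Kazhdan's property (T)}, J. Inst. Math. Jussieu 15 (2016).

\bibitem{Pan} A. E. Pankrat'ev, \emph{Hyperbolic products of groups}, Moscow Univ. Math. Bull. 54 (1999).

\bibitem{Pau} L. P\u{a}unescu, \emph{On sofic actions and equivalence relations}, J. Funct. Anal. 261 (2011).

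\bibitem{Pi} J. Pinke, \emph{Infranormal Kazhdan subgroups and instability in finite actions}, arXiv:2610.35841.

\bibitem{SZ} G. Stuck and R. Zimmer, \emph{Stabilizers for ergodic actions of higher rank semisimple groups}, Ann. of Math. 139 (1994).

\bibitem{Th} A. Thom, \emph{Permutation stability of the integral special linear group and applications}, arXiv:2612.24298.

\bibitem{Wil} J. Willis, \emph{Very flexible stability and invariant random subgroups}, arXiv:2612.41133.

\bibitem{Wise} D. Wise, \emph{Subgroup separability of graphs of free groups with cyclic edge groups}, Q. J. Math. 51 (2000).

\bibitem{Zh} T. Zheng, \emph{On rigid stabilizers and invariant random subgroups of groups of homeomorphisms}, arXiv:1901.04428.

\end{thebibliography}

\end{document}
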